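# Rational injectivity of assembly for compact operators and unconditional group algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yu proved that the algebraic K-theory assembly map with coefficients in the Schatten class operators is rationally injective for every group. We prove the same for the ring of all compact operators. More strongly, the assembly map to the K-theory of $\ell^1G$, or of any unconditional completion of $\mathbb CG$, is rationally injective for every countable group $G$. It follows that the reduced Baum–Connes map is rationally injective for every countable group with rapid decay. No growth condition on cohomology is needed.

## 1. Introduction

Let $\mathcal K$ be the compact operators on a separable infinite-dimensional Hilbert space, and let $\mathcal S\subset\mathcal K$ be the union of the Schatten ideals. Yu [Y] proved that
$$H_n^G(E_{\mathcal{VCY}}G;\mathbf K(\mathcal S))\longrightarrow K_n(\mathcal SG)$$
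is rationally injective for every group $G$.

An *unconditional completion* [La] is a Banach algebra $\mathcal A$ containing $\mathbb CG$ as a dense subalgebra, such that $|f|\le|f'|$ implies $\|f\|\le\|f'\|$ for $f,f'\in\mathbb CG$. Examples are $\ell^1G$ and the algebra $\mathcal A_{\max}G$ with norm $\big\||f|\big\|_{C_r^*G}$. Since $K^{\rm top}_*(\ell^1(G,\mathcal K))=K_*^{\rm top}(\ell^1G)$, Yu's map can be continued along the chain
$$K_n(\mathcal SG)\to K_n(\mathcal KG)\to K_n^{\rm top}(\ell^1G)\to K_n^{\rm top}(\mathcal A_{\max}G)\to K_n^{\rm top}(C_r^*G).\tag{1}$$
Injectivity at any stage implies injectivity at the earlier ones.

**Previous results.** To my knowledge, only the first stage was known for all groups. Cortiñas and Tartaglia [CTa] reproved it, in an equivalent form for the homotopy K-theory of each Schatten ideal. The results at later stages restrict either the group or the homology classes:

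- Injectivity into $K_*(C_r^*G)$ holds for large classes of groups, including those that coarsely embed in Hilbert space [STY] and lacunary hyperbolic groups [AF].
- Classes in $K_*(BG)$ detected by products of cohomology classes of degree at most two survive in $K_*(C^*_{\max}G)$, hence in $K_*(\ell^1G)$ [HS].
- Classes detected by cocycles of polynomial growth survive in $K_*(C_r^*G)$ if $G$ has rapid decay [CM]. See [E] for a Banach algebra version.
- Classes detected by cocycles of subexponential growth survive in $K_*(\mathcal A_{\max}G)$ [JO].

At the last stage of (1), OpenAI announced a counterexample to rational injectivity in 2026; see [O, §9.4.2].

**New results.** We prove rational injectivity for all groups at every other stage of (1).

**Theorem A.** *For every countable group $G$ and every unconditional completion $\mathcal A$, Lafforgue's assembly map $K_n^G(\underline EG)\to K^{\rm top}_n(\mathcal A)$ is rationally injective. In particular, this holds for the Bost assembly map, where $\mathcal A=\ell^1G$.*

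**Theorem B.** *For every group $G$, every $n\in\mathbb Z$, and $I=\mathcal S$ or $\mathcal K$, the composite*
$$H_n^G(E_{\mathcal{VCY}}G;\mathbf K(I))\to K_n(IG)\to K_n^{\rm top}(\mathcal A_{\max}G)$$
*is rationally injective. In particular, Yu's theorem holds with $\mathcal K$ in place of $\mathcal S$.*

Say that $G$ has *subexponential decay* if, for some length function, $\|f\|_{C_r^*G}\le e^{o(R)}\|f\|_2$ uniformly for $f\in\mathbb CG$ supported in the ball of radius $R$. Rapid decay is the case of a polynomial bound.

**Theorem C.** *If a countable group $G$ has subexponential decay, then the Baum–Connes map $K_n^G(\underline EG)\to K^{\rm top}_n(C_r^*G)$ is rationally injective.*

Theorem C removes the cohomological hypothesis from the theorem of Connes and Moscovici. We make no claim about integral injectivity or surjectivity.

**Method.** A group cocycle can grow too fast to extend to $\mathcal A$. We turn it into a cyclic cochain of large degree $N$, given by a differential form on a space of loops in $G$, and cut that form off where the loops spread out. The resulting cochain is continuous but not closed. We construct a connection for loop rotation whose curvature has very small powers in the cutoff region (Proposition 3.1). This makes the error negligible as $N\to\infty$.

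The scheme is modelled on equivariant localization on loop spaces (Witten, Atiyah, Bismut, Jones–Petrack). The form $\theta_0$ below is essentially Kontsevich's connection on polygon bundles. The Gibbs measures are in the spirit of Besson–Courtois–Gallot, and Lemma 3.3 is a form of the Matsaev and Gohberg–Krein estimate for Volterra operators. The plan of estimating Chern characters in high degree was suggested by my recollection of work on the Bass conjecture attributed to OpenAI. I have not consulted that work and use no result from it.

## 2. Loops and cyclic cochains

Let $G$ be countable. Choose a length function with $\sum_h e^{-|h|/2}<\infty$; the word length in which the $i$-th generator has weight $4i$ will do. Balls are then finite. Put $\operatorname{dist}(x,y)=|x^{-1}y|$.

Fix $g\in G$ of finite order $r$, with centralizer $Z_g$. The case $g=1$ is allowed. Give $\mathbb T=\mathbb R/r\mathbb Z$ its invariant probability measure.

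A *loop of degree $N$* is a sequence $\mathbf x=(x_i)_{i\in\mathbb Z}$ in $G$ with $x_{i+N+1}=gx_i$. Put
$$h_i=x_{i-1}^{-1}x_i,\qquad \operatorname{len}\mathbf x=\sum_{i=0}^N|h_i|.$$
The map $\mathbf x\mapsto(h_0,\dots,h_N)$ identifies $Z_g$-orbits of loops with tuples whose product is conjugate to $g$.

Let $D_N$ be the space of nondecreasing real sequences $(s_i)$ with $s_{i+N+1}=s_i+1$. Its coordinates are $s_0,\dots,s_N$. Write $\partial_i=\partial/\partial s_i$ and $X=\sum_{i=0}^N\partial_i$. The quotient of $D_N$ by the flow of $X$ is the simplex $\Delta^N$, with barycentric coordinates $t_i=s_{i+1}-s_i$. We compute integrals over $\Delta^N$ on the slice $s_0=0$, which has volume $1/N!$. *Coefficients* of forms always refer to the basis $ds_I$.

A loop and a point of $D_N$ define a step function $\gamma:\mathbb T\to G$, equal to $x_i$ on $[s_i,s_{i+1})$. Its occupation measure
$$m=\int_{\mathbb T}\delta_{\gamma(s)}\,ds$$
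is $g$-invariant, depends only on the $t_i$, and satisfies $\|\partial_i m\|_1\le2$. For $L>0$, put
$$Q_L=(m\otimes m)\{(x,y):\operatorname{dist}(x,y)\le L\}.$$

A *natural form* $\alpha$ assigns a smooth form $\alpha_{\mathbf x}$ on $D_N$ to every loop of every degree $N$, subject to two conditions:

- It is invariant under $Z_g$, under the flow of $X$, and under the shift of indices.
- On the face $t_i=0$ it restricts to the form of the loop with $x_i$ deleted in each period.

It is *basic* if $\iota_X\alpha=0$. A *connection* is a natural 1-form $\vartheta$ with $\vartheta(X)=1$; then $d\vartheta$ is basic. One connection is
$$\theta_0=\sum_{i=0}^Nt_i\,ds_i,\qquad d\theta_0=-\sum_{i=0}^Nds_i\wedge ds_{i+1}.$$

Let $W=S^p$ with $p\ge2$. Write $\mathrm{Mat}$ for complex matrices of some fixed size, and put $\mathcal R=C^\infty(W,\mathrm{Mat})\otimes\mathbb CG$. For $f_i\in C^\infty(W,\mathrm{Mat})$, fibre integration gives a $p$-form on $D_N$ with constant coefficients,
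$$\beta(f_0,\dots,f_N)=\int_W\operatorname{tr}\prod_{i=0}^N(f_i+ds_i\wedge df_i).$$
The derivations $\iota_X$ and $d_W$ agree on each factor, so $\iota_X\beta=0$ by Stokes' theorem.

For a basic natural form $\alpha$ of degree $N-p$, define an $N$-cochain on $\mathcal R$ by
$$\Phi[\alpha](f_0h_0,\dots,f_Nh_N)=\int_{\Delta^N}\alpha_{\mathbf x}\wedge\beta(f_0,\dots,f_N).$$
The value is zero if $h_0\cdots h_N$ is not conjugate to $g$.

The factors in $\beta$ are even, and the shift changes the orientation of $\Delta^N$ by $(-1)^N$. Hence $\Phi[\alpha]$ is cyclic. On the face $t_i=0$, the steps $h_i,h_{i+1}$ merge into $h_ih_{i+1}$, and the two corresponding factors of $\beta$ multiply to the factor for $f_if_{i+1}$. Stokes' theorem therefore gives
$$b\,\Phi[\alpha]=\Phi[d\alpha],\tag{2}$$
where $b$ is the Hochschild coboundary.

## 3. A connection with small curvature powers

**Proposition 3.1.** *Let $a,\varepsilon>0$. There is $L_0$ such that, for every sufficiently large $N$, there is a connection $\vartheta_*$ with the following properties on loops of degree at most $N+1$.*

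1. *The coefficients of $\vartheta_*$ and $d\vartheta_*$ are bounded by a polynomial in $\operatorname{len}\mathbf x$, which may depend on $N$.*
2. *Let $L\ge L_0$ and $N/4+1\le n\le N/2$. At all points where $Q_L\le0.9$, the coefficients of $(d\vartheta_*)^n$ are bounded by $n!\,\varepsilon^Ne^{a\operatorname{len}\mathbf x}$.*

In this section $C$ denotes constants depending only on $r$ and the length function. We use a parameter $T\ge2$, to be chosen last, and assume $N\ge T^3$.

### 3.1 Gibbs measures

For a signed measure $\rho$ on $G$ with finite first moment, put
$$f_\rho(y)=\sum_x\rho(x)\operatorname{dist}(x,y).$$
Let $z_t=\sum_he^{-t|h|}$. If $\rho$ is a probability measure, define
$$\Gamma\rho=\frac{e^{-f_\rho}}{\sum_ye^{-f_\rho(y)}},\qquad
F(\rho)=-\log\Big(z_1^{-1}\sum_ye^{-f_\rho(y)}\Big),\qquad
\Psi(\rho)=e^{-F(\rho)/T}\sqrt{\Gamma\Gamma\rho}\in\ell^2G.$$

These maps are smooth on the simplex of measures supported in any given finite set. Indeed, $\rho\mapsto f_\rho-|\cdot|$ is affine into $\ell^\infty G$, so $\Gamma\rho$ is smooth in the norm of $\ell^1(G,1+|\cdot|)$. Then $f_{\Gamma\rho}-|\cdot|$ is smooth into $\ell^\infty G$, and so $\Psi$ is smooth into $\ell^2G$.

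**Lemma 3.2.** *Let $\rho$ be a finitely supported probability measure, and put $\nu=\Gamma\rho$ and $\nu'=\Gamma\nu$. Let $v,v'$ be finitely supported real measures of total mass zero.*

*(a) $0\le F(\rho)\le f_\rho(x)$ for every $x$.*

*(b) $\|f_\rho\|_{L^2(\nu)}+\|\operatorname{dist}\|_{L^2(\nu\otimes\nu')}\le C(1+F(\rho))$.*

*(c) $DF_\rho(v)=\mathbb E_\nu f_v$ and $D^2F_\rho(v,v')=-\operatorname{Cov}_\nu(f_v,f_{v'})$. In particular, $F$ is concave.*

*(d) $D\Psi_\rho(v)=B_\rho(f_v\sqrt\nu)$ for an operator $B_\rho$ on $\ell^2G$ with $\|B_\rho\|_{\rm HS}\le CT$.*

*Proof.* Jensen's inequality gives $\sum_ye^{-tf_\rho(y)}\le z_t$ for $t=\frac12,1$. Together with $f_\rho(y)\le f_\rho(x)+\operatorname{dist}(x,y)$, this proves (a).

It also gives $\mathbb E_\nu e^{f_\rho/2}\le z_{1/2}e^{F(\rho)}$. Thus $\nu\{f_\rho>2F(\rho)+t\}\le z_{1/2}e^{-t/2}$, and
$$\|f_\rho\|_{L^2(\nu)}\le2F(\rho)+C.$$
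These arguments need only a finite first moment, so they apply to $\nu$ as well. Since $F(\nu)\le\mathbb E_\rho f_\nu=\mathbb E_\nu f_\rho$, we get $\|f_\nu\|_{L^2(\nu')}\le4F(\rho)+C$. Now (b) follows from
$$\operatorname{dist}(y,z)\le f_\nu(y)+f_\nu(z)\le f_\rho(y)+\mathbb E_\nu f_\rho+f_\nu(z).$$

Differentiation gives $D\Gamma_\rho(v)=-\nu\,(f_v-\mathbb E_\nu f_v)$, and (c) follows.

For (d), let $H$ be the operator with kernel $\sqrt{\nu'(z)}\operatorname{dist}(z,y)\sqrt{\nu(y)}$. Let $\Pi,\Pi'$ be the projections onto the orthogonal complements of $\sqrt\nu,\sqrt{\nu'}$. The chain rule gives the formula in (d) with
$$B_\rho=e^{-F(\rho)/T}\Big(\tfrac12\Pi'H\Pi-T^{-1}\langle\sqrt\nu,\cdot\,\rangle\sqrt{\nu'}\Big).$$
By (b), its Hilbert–Schmidt norm is at most $Ce^{-F/T}(1+F)\le CT$. ∎

### 3.2 An operator estimate

On the real Hilbert space $\mathcal H=L^2(\mathbb T,\ell^2G)$, define
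$$J\phi(s)=\int_0^r\Big(\tfrac12\operatorname{sgn}(s-s')-\frac{s-s'}r\Big)\phi(s')\,ds',\qquad 0\le s\le r.$$
This operator is skew-adjoint, commutes with translations, and satisfies $\partial_sJ\phi=\phi-\int_{\mathbb T}\phi$.

**Lemma 3.3.** *Let $B$ act on $\mathcal H$ by a measurable family of operators $B_s$ with $\|B_s\|_{\rm HS}\le CT$. Then the singular values of $B^*JB$ satisfy $\sigma_j\le CT^2/j$.*

*Proof.* Complexify. Let $V$ be the operator with kernel $1_{s'<s}B_s^*B_{s'}$. It is Hilbert–Schmidt. It is also quasinilpotent, being a Volterra operator with bounded kernel.

For bounded scalar functions $u,u'$, the kernel $u(s)B_s^*B_{s'}u'(s')$ defines a product of two Hilbert–Schmidt operators, of trace norm at most $CT^2\|u\|_\infty\|u'\|_\infty$. Consequently the positive operator $S=V+V^*$ has trace at most $CT^2$, and $B^*JB-\frac12(V-V^*)$ has trace norm at most $CT^2$. It therefore suffices to bound the singular values $\sigma_j$ of $V-V^*$.

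For $z>0$, write
$$1+z(V-V^*)=(1+2zV)(1+Y),\qquad Y=-z(1+2zV)^{-1}S.$$
Since $S\ge0$, we have $\|(1+2zV)^{-1}\|\le1$, so $\|Y\|_1\le z\operatorname{tr}S$. Quasinilpotence gives $\det_2(1+2zV)=1$. The product formula for regularized determinants [S, Ch. 9] now yields
$$\prod_j(1+z^2\sigma_j^2)^{1/2}=\big|{\det}_2(1+z(V-V^*))\big|=|\det(1+Y)|\,e^{z\operatorname{tr}S}\le e^{2z\operatorname{tr}S}.$$
Taking $z=1/\sigma_j$ gives $2^{j/2}\le e^{2\operatorname{tr}S/\sigma_j}$. Hence $\sigma_j\le6\operatorname{tr}S/j$. ∎

### 3.3 Construction of the connection

Smooth the step function $\gamma$ with the heat kernel $\kappa_\tau(s)=(4\pi\tau)^{-1/2}e^{-s^2/4\tau}$:
$$\rho_\tau(s)=\int_{\mathbb R}\kappa_\tau(s-s')\,\delta_{\gamma(s')}\,ds'.$$
Then $\partial_\tau\rho=\partial_s^2\rho$ and $X\rho=-\partial_s\rho$. Moreover
$$\partial_i\rho_\tau(s)=\sum_{u\in\mathbb Z}\kappa_\tau(s-s_i-u)\,(\delta_{g^ux_{i-1}}-\delta_{g^ux_i}).$$
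Put $w_i=1+|h_i|$. Since $|f_{\delta_x-\delta_y}|\le\operatorname{dist}(x,y)$, for $\tau\le1$ we have
$$\int_{\mathbb T}\|f_{\partial_i\rho_\tau}\|_\infty^2\le Cw_i^2\tau^{-1/2},\qquad
\int_{\mathbb T}\|f_{\partial_i\partial_s\rho_\tau}\|_\infty^2\le Cw_i^2\tau^{-3/2}.\tag{3}$$

Set $\tau_0=N^{-2}$ and $\tau_1=T^6N^{-2}$. We use these same values on loops of all degrees. Let $\psi=\Psi(\rho_{\tau_1}(\cdot))\in\mathcal H$, and define
$$\theta_1=-\int_{\tau_0}^{\tau_1}\!\!\int_{\mathbb T}DF_{\rho_\tau}(d\,\partial_s\rho_\tau)\,ds\,d\tau,\qquad
\theta_2=\langle J\psi,d\psi\rangle,\qquad
\Theta=\frac{\theta_0+\theta_1}T+\theta_2.$$
Here $d$ is the differential on the space of times $(s_i)$. The forms $\theta_1,\theta_2$ are natural, because they are built from $\gamma$ by formulas invariant under $G$ and under time translation. We have
$$\theta_1(X)=\int_{\mathbb T}F(\rho_{\tau_1})-\int_{\mathbb T}F(\rho_{\tau_0}),\qquad
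\theta_2(X)=\frac12\iint_{\mathbb T^2}\|\psi(s)-\psi(s')\|^2.\tag{4}$$
Both are nonnegative, the first by concavity of $F$. Hence $\mathcal E:=\Theta(X)\ge1/T$, and
$$\vartheta_*=\Theta/\mathcal E$$
is a connection. From now on loops have degree at most $N+1$.

**Lemma 3.4.** *There are $L_0=L_0(T)$ and an absolute constant $c_0>0$ such that $\mathcal E\ge c_0$ whenever $L\ge L_0$, $Q_L\le0.9$ and $\operatorname{len}\mathbf x\le TN/2$.*

*Proof.* By Lemma 3.2(a),
$$\int_{\mathbb T}F(\rho_{\tau_0})\le\int_{\mathbb R}\kappa_{\tau_0}(u)\int_{\mathbb T}\operatorname{dist}(\gamma(s+u),\gamma(s))\,ds\,du
\le\operatorname{len}\mathbf x\int_{\mathbb R}|u|\kappa_{\tau_0}(u)\,du\le T.$$
If $\theta_1(X)\ge T$, then $\mathcal E\ge1$. So by (4) we may assume $\int_{\mathbb T}F(\rho_s)\le2T$, where $\rho_s=\rho_{\tau_1}(s)$.

Call $s$ *good* if $F(\rho_s)\le100T$. The good times have measure at least $0.98$. Put $\nu_s'=\Gamma\Gamma\rho_s$. By Lemma 3.2(b), there is $R=CT$ such that for every good $s$ we can choose $y_s\in G$, measurably in $s$, with
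$$f_{\rho_s}(y_s)+f_{\nu'_s}(y_s)\le R.$$
Set $L_0=20200R$. Since $m=\int_{\mathbb T}\rho_s$,
$$\iint(\rho_s\otimes\rho_{s'})\{\operatorname{dist}>L\}\,ds\,ds'=1-Q_L\ge0.1.$$
Pairs with a bad member contribute at most $0.04$. By Markov's inequality, good pairs with $\operatorname{dist}(y_s,y_{s'})\le200R$ contribute at most $202R/L\le0.01$. So the remaining good pairs have measure at least $0.05$.

For such a pair, the balls of radius $100R$ about $y_s$ and $y_{s'}$ are disjoint. They carry at least $0.99$ of the mass of $\nu'_s$ and $\nu'_{s'}$ respectively. Thus $\langle\sqrt{\nu'_s},\sqrt{\nu'_{s'}}\rangle\le0.2$, and so $\|\psi(s)-\psi(s')\|^2\ge e^{-200}$. By (4), $\mathcal E\ge e^{-200}/40$. ∎

For a 2-form $\Omega$, write $e^\Omega=\sum_I\operatorname{Pf}_I(\Omega)\,ds_I$. Then $\operatorname{Pf}_I(\Omega)^2=\det(\Omega(\partial_i,\partial_j))_{i,j\in I}$.

**Lemma 3.5.** *At every point, $|\operatorname{Pf}_I(d\Theta)|\le C^NT^{-|I|/4}\prod_{i\in I}w_i$.*

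*Proof.* The form $e^{d\Theta}$ is a product of three exponentials, and there are at most $3^{N+2}$ ways to split $I$ among them. So it suffices to prove the bound for each summand of $d\Theta$.

For $d\theta_0/T$, each row of the matrix has norm at most $2/T$. Hadamard's inequality bounds the determinant by $(2/T)^{|I|}$.

For $d\theta_1/T$, Lemma 3.2(c) gives
$$d\theta_1(\partial_i,\partial_j)=\langle u_i,v_j\rangle-\langle v_i,u_j\rangle.$$
The inner product is that of $L^2([\tau_0,\tau_1]\times\mathbb T\times G)$ with measure $d\tau\,ds\,\Gamma\rho_\tau(s)$. The vectors $u_i$ and $v_i$ are $\tau^{-1/4}f_{\partial_i\rho}$ and $\tau^{1/4}f_{\partial_i\partial_s\rho}$, with their means over $G$ subtracted. By (3),
$$\|u_i\|^2+\|v_i\|^2\le Cw_i^2\int_{\tau_0}^{\tau_1}\frac{d\tau}\tau\le Cw_i^2\log T.$$
Apply Gram's inequality to the vectors $(u_i,v_i)$ and $(v_j,-u_j)$. It bounds the determinant for $d\theta_1/T$ by $(CT^{-1}\log T)^{|I|}\prod_Iw_i^2$. This suffices, because $\log T\le\sqrt T$.

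For $d\theta_2$, Lemma 3.2(d) gives $\partial_i\psi=BA_i$, where
$$B_s=B_{\rho_{\tau_1}(s)},\qquad A_i(s)=f_{\partial_i\rho_{\tau_1}(s)}\sqrt{\Gamma\rho_{\tau_1}(s)}.$$
The operator $B$ does not depend on $i$, and $\|A_i\|^2\le Cw_i^2N/T^3$ by (3). We have $d\theta_2(\partial_i,\partial_j)=2\langle B^*JBA_i,A_j\rangle$. The norm of the $|I|$-th exterior power of an operator is the product of its first $|I|$ singular values. So Lemma 3.3 bounds the determinant by
$$\frac{(CT^2)^{|I|}}{|I|!}\prod_I\|A_i\|^2\le\frac{N^{|I|}}{|I|!}\Big(\frac CT\Big)^{|I|}\prod_Iw_i^2\le e^N\Big(\frac CT\Big)^{|I|}\prod_Iw_i^2.\qquad∎$$

*Proof of Proposition 3.1.* By (3) and Lemma 3.2, $|\Theta(\partial_i)|\le C\sqrt N\,w_i$. Invariance gives $d\mathcal E=-\iota_Xd\Theta$. Lemma 3.5 with $|I|=2$ therefore yields $|\partial_i\mathcal E|\le C^Nw_i\sum_jw_j$. Since $\mathcal E\ge1/T$, this proves part 1.

For part 2, expand
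$$(d\vartheta_*)^n=\mathcal E^{-n}(d\Theta)^n-n\,\mathcal E^{-n-1}d\mathcal E\wedge\Theta\wedge(d\Theta)^{n-1}.$$
By Lemma 3.5 and $n-1\ge N/4$, its coefficients are at most
$$n!\,C^N\,T^{-N/8}\max(1,\mathcal E^{-1})^N\prod_iw_i^2.$$
We have $\prod_iw_i^2\le C_a^Ne^{a\operatorname{len}\mathbf x/2}$, with $C_a$ independent of $T$ and $N$.

If $\operatorname{len}\mathbf x\le TN/2$, Lemma 3.4 gives $\mathcal E^{-N}\le c_0^{-N}$. Otherwise
$$\mathcal E^{-N}\le T^N\le e^{2T^{-1}\log T\,\operatorname{len}\mathbf x}\le e^{a\operatorname{len}\mathbf x/2},$$
provided $4\log T\le aT$. In both cases the coefficients are at most $n!\,(C_a'T^{-1/8})^Ne^{a\operatorname{len}\mathbf x}$, with $C_a'$ independent of $T$ and $N$. Choose $T$ so large that also $C_a'T^{-1/8}\le\varepsilon$. ∎

## 4. Almost closed cochains

Fix a class in $H^k(Z_g;\mathbb C)$ with $k\equiv p\pmod2$. Since $\langle g\rangle$ is finite, the class comes from an alternating homogeneous cocycle on $Z_g/\langle g\rangle$. Pull this back along a $Z_g$-equivariant retraction $G\to Z_g$. We obtain an alternating $Z_g$-invariant cocycle $\xi:G^{k+1}\to\mathbb C$ that is $\langle g\rangle$-invariant in each variable separately.

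Choose smooth functions $\chi_1,\chi_2,\chi_3:\mathbb R\to[0,1]$ that increase from $0$ to $1$ on the intervals $[0.5,0.6]$, $[0.8,0.9]$, $[0.95,1]$ respectively, and are constant on either side. Fix $L$ and write $Q=Q_L$.

Where $Q>0.7$, let $\pi$ be the probability measure proportional to
$$y\longmapsto m(y)\,\chi_1\big(m(B(y,L))\big),$$
where $B(y,L)$ is the closed ball. Since $Q=\sum_ym(y)\,m(B(y,L))$, the normalizing sum is at least $0.1$. Hence $\|\partial_i\pi\|_1$ is bounded by an absolute constant.

Two sets of $m$-measure greater than $\frac12$ meet. So the support of $\pi$ is a $g$-invariant set of diameter at most $2L$. There are finitely many such sets modulo $Z_g$, because $y\mapsto y^{-1}gy$ is injective on $Z_g\backslash G$. If the vertices of the loop form a set of diameter at most $L$, then $Q=1$ and $\pi=m$.

Define
$$\omega=\sum\xi(y_0,\dots,y_k)\,\pi(y_0)\,d\pi(y_1)\cdots d\pi(y_k)=\sum\xi(1,y_1,\dots,y_k)\,d\pi(y_1)\cdots d\pi(y_k).$$
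The two expressions agree by the cocycle identity and $\sum\pi=1$. The second shows that $\omega$ is closed. The first shows that $\chi_2(Q)\omega$ is natural and basic. It also shows that the coefficients of $\chi_2(Q)\omega$ and of $d\chi_2(Q)\wedge\omega$ are bounded by a constant depending on $\xi$ and $L$, but not on the loop or its degree.

Given $a,\varepsilon>0$, take $L\ge L_0$ and large $N=2n+k+p$. With $\vartheta_*$ from Proposition 3.1, put
$$\vartheta=\chi_3(Q)\theta_0+(1-\chi_3(Q))\vartheta_*,\qquad
\Phi_N=\Phi\big[\chi_2(Q)\,\omega\wedge(d\vartheta)^n\big].$$
By (2),
$$b\Phi_N=\Phi\big[d\chi_2(Q)\wedge\omega\wedge(d\vartheta_*)^n\big],\tag{5}$$
and this form is supported in $0.8\le Q\le0.9$.

For an idempotent $e$, write $\Phi_N(e)=\Phi_N(e,\dots,e)$. This is additive under direct sums and vanishes if $e$ is constant on $W$.

Fix an unconditional completion $\mathcal A$. For $a\ge0$, let $\mathcal B_a$ be the completion of $\mathrm{Mat}\otimes\mathbb CG$ in the algebra norm
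$$\Big\|\sum f_hh\Big\|_a=\Big\|\sum e^{a|h|}\|f_h\|\,h\Big\|_{\mathcal A}.$$
The algebra $\mathcal R$ is dense in the Banach algebra $C^1(W,\mathcal B_a)$.

**Lemma 4.1.** *The cochain $\Phi_N$ extends continuously to $C^1(W,\mathcal B_a)$. On this algebra*
$$\|b\Phi_N\|\le C'(N+2)^{k+p+2}\frac{n!}{(N+1)!}\,\varepsilon^N,$$
*where $C'$ is independent of $N$.*

*Proof.* Suppose $Q>\frac12$ somewhere on the simplex of a loop. Then some ball of radius $L$ has $m$-measure greater than $\frac12$, and it meets its $g^{-1}$-translate in a set of positive measure. So $|x_i^{-1}gx_i|\le2L$ for some $i$. That is, some cyclic rotation of the product of the steps has length at most $2L$.

For nonnegative $u_0,\dots,u_j\in\mathbb CG$ and $h\in G$, unconditionality gives
$$\sum_{h_0\cdots h_j=h}\ \prod_iu_i(h_i)\le\|h\|_{\mathcal A}^{-1}\prod_i\|u_i\|_{\mathcal A}.$$
The sum of $\prod u_i(h_i)$ over all contributing tuples is therefore at most
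$$(j+1)\sum_{|h|\le2L}\|h\|_{\mathcal A}^{-1}\prod_i\|u_i\|_{\mathcal A}.$$

Apply this at each point of $W$. Take $u_i(h)$ to be $e^{a|h|}$ times the norm of the $h$-coefficient of the $i$-th argument, or of one of its first derivatives. Proposition 3.1(1) then gives continuity of $\Phi_N$.

In (5), there are at most $(N+2)^{k+p+1}$ ways to choose the differentials supplied by $d\chi_2(Q)\wedge\omega$ and by $\beta$. The remaining coefficient is bounded by Proposition 3.1(2), and the simplex has volume $1/(N+1)!$. This gives the estimate. ∎

Call a Banach algebra $A$ *admissible* in either of two cases:

- $A=\mathcal A$ is an unconditional completion.
- $G$ has subexponential decay and $A=C_r^*G$. In this case take $\mathcal A=\mathcal A_{\max}G$.

**Proposition 4.2.** *Let $A$ be admissible. Suppose we are given finitely many pairs of idempotents $e_0,e_1\in\mathcal R$, each pair joined by a path of idempotents in $C(W,\mathrm{Mat}\otimes A)$. Then $a,\varepsilon$ can be chosen so that, for every fixed $L\ge L_0$ and each pair,*
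$$\frac{N!}{(N/2)!}\big(\Phi_N(e_1)-\Phi_N(e_0)\big)\longrightarrow0.$$

*Proof.* Approximate each path uniformly by a smooth map $f:W\times[0,1]\to\mathrm{Mat}\otimes\mathbb CG$ with the same endpoints and with support in a fixed finite subset of $G$. We may arrange that $\sup\|f^2-f\|<\frac14$ in the norm of $\mathrm{Mat}\otimes A$. Then, for some $j$,
$$\sup\|(f^2-f)^j\|_0<4^{-j}.$$
For $A=\mathcal A$ this is immediate. For $A=C_r^*G$, the power $u=(f^2-f)^j$ is supported in a ball of radius $O(j)$ for the length function in the decay condition. Hence $\|u\|_0\le e^{o(j)}\|u\|_2\le e^{o(j)}\|u\|_{C_r^*}$, and any large $j$ works.

The supports are finite, so the same strict inequality holds for $\|\cdot\|_a$ when $a>0$ is small. The spectrum of $f$ in $\mathcal B_a$ then misses the line $\operatorname{Re}z=\frac12$. Riesz projection gives a smooth path of idempotents $e_t$ in $C^1(W,\mathcal B_a)$ with the prescribed endpoints.

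Put $y_t=[\dot e_t,e_t]$, so that $\dot e_t=[y_t,e_t]$. Since $N$ is even and $\Phi_N$ is cyclic,
$$\frac d{dt}\Phi_N(e_t)=(N+1)\,\Phi_N(\dot e_t,e_t,\dots,e_t)=(N+1)\,b\Phi_N(y_t,e_t,\dots,e_t).$$
Let $\Lambda\ge1$ bound the norms of all the $e_t$ and $y_t$. It does not depend on $\varepsilon$, so we may take $\varepsilon=1/(2\Lambda)$. By Lemma 4.1 and $n\le N/2$, the expression in the statement is bounded by a polynomial in $N$ times $2^{-N}$. ∎

## 5. Evaluation on flat bundles

Choose one representative of each conjugacy class of elements of finite order. The letters $c$ and $g$ now denote such representatives.

A *test cycle* $(M,c)$ consists of a closed manifold $M$, a principal $Z_c$-bundle over $M$, and a framed embedding $M\times\mathbb R^{2j}\subset\mathbb R^p\subset W$ with $j\ge1$. It determines a class $[M]\in H_{p-2j}(Z_c;\mathbb C)$.

Choose a finite good cover of $M$, transition elements $y_{uv}\in Z_c$, and smooth real functions $\eta_u$ subordinate to the cover with $\sum\eta_u^2=1$. The Mishchenko idempotent is $P=(\eta_u\eta_vy_{uv})$. For a character $\lambda$ of $\langle c\rangle$, put
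$$q_\lambda=|\langle c\rangle|^{-1}\sum_{h\in\langle c\rangle}\lambda(h)h.$$
This idempotent commutes with $P$.

For each $j$, fix a smooth Bott projection $\mathfrak b_0$ on $\mathbb R^{2j}$, equal to a constant $\mathfrak b_\infty$ outside the unit ball. Put $\mathfrak b=\mathfrak b_0\oplus0$. Let $\mathfrak b'$ be a smooth projection depending only on the radius, equal to $0\oplus\mathfrak b_\infty$ on the unit ball and to $\mathfrak b_\infty\oplus0$ outside the ball of radius $2$. Define
$$E_\lambda=Pq_\lambda\otimes\mathfrak b+(1-Pq_\lambda)\otimes\mathfrak b'.$$
This extends by a scalar constant $E_\infty$ to an idempotent in $\mathcal R$. Put
$$[M,\lambda]=[E_\lambda]-[E_\infty]\in K_0(C_0(\mathbb R^p,A))=K_p^{\rm top}(A).$$
The radial projection $\mathfrak b'$ has trivial reduced class. So $[M,\lambda]$ is the product of $[Pq_\lambda]$ with the Bott class, extended by zero to $\mathbb R^p$.

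Write $\operatorname{Av}_\lambda$ for the weighted average $|\langle c\rangle|^{-1}\sum_\lambda\overline{\lambda(c)}\,(\cdot)$.

**Lemma 5.1.** *Let $L$ be sufficiently large in terms of the test cycle. Then $\operatorname{Av}_\lambda\Phi_N(E_\lambda)=0$ unless $c=g$ and $\dim M=k$. In that case*
$$\operatorname{Av}_\lambda\Phi_N(E_\lambda)=\pm\,c_{k,p,r}\frac{(N/2)!}{N!}\,\langle\xi,[M]\rangle.$$
*Here $c_{k,p,r}\ne0$, and the sign depends only on $N,k,p$.*

*Proof.* We compute the integrand locally on $W$, using the slice $s_0=0$.

*Step 1: removing the torsion.* Locally we may write $y_{uv}=y_u^{-1}y_v$, with the $y_u$ in a fixed finite subset of $Z_c$. Put
$$P_0=(\eta_u\eta_v),\qquad e=P_0\otimes\mathfrak b+(1-P_0)\otimes\mathfrak b',\qquad e'=1\otimes\mathfrak b'.$$
Write $eq_1+e'(1-q_1)=\sum_{h\in\langle c\rangle}V(h)h$, where $q_1$ corresponds to the trivial character. The $(u,v)$ block of $E_\lambda$ is $\sum_h\lambda(h)V(h)_{uv}\,y_u^{-1}hy_v$.

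The terms of $\Phi_N(E_\lambda)$ are thus indexed by $u_0,\dots,u_N$, with $u_{-1}=u_N$, and by $c_0,\dots,c_N\in\langle c\rangle$. The steps are $h_i=y_{u_{i-1}}^{-1}c_iy_{u_i}$, and their product is $c_0\cdots c_N$. Averaging over $\lambda$ retains exactly the terms where this product is $c$. So the result is zero if $c\ne g$.

Let $c=g$. The loop is $x_i=c_0\cdots c_iy_{u_i}$, and its vertices lie in a fixed finite set. For large $L$ we therefore have $Q=1$, $\vartheta=\theta_0$, and
$$\omega=\sum\xi(1,y_{v_1},\dots,y_{v_k})\,dm_{v_1}\cdots dm_{v_k},\qquad m_v=\sum_{u_i=v}t_i.$$
These forms do not depend on the $c_i$. Summing $V(c_0)\otimes\dots\otimes V(c_N)$ over $c_0\cdots c_N=g$ gives $r^{-1}e^{\otimes(N+1)}$ plus a multiple of $(e')^{\otimes(N+1)}$. The latter contributes nothing, since $e'$ depends on one variable and $p\ge2$.

*Step 2: integrating over the simplex.* Introduce formal odd variables $\zeta_u$. Let $\Xi$ be the linear functional that vanishes outside $\zeta$-degree $k$ and satisfies
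$$\Xi(\zeta_{v_1}\cdots\zeta_{v_k})=\xi(1,y_{v_1},\dots,y_{v_k}).$$
Then $\omega=\pm k!\,\Xi\exp(\sum_vdm_v\,\zeta_v)$, and
$$\exp\Big(\sum_vdm_v\,\zeta_v\Big)=\prod_i\big(1+ds_i(\zeta_{u_{i-1}}-\zeta_{u_i})\big).$$
Put $\nabla e=de+[\operatorname{diag}(\zeta_u),e]$. Multiplying this exponential by the integrand of $\beta$ and summing over the $u_i$ gives $\operatorname{tr}\prod_i(e+ds_i\nabla e)$.

Since $\nabla$ is a derivation, $e$ commutes with $(\nabla e)^2$, and $e(\nabla e)^ie=0$ for odd $i$. On the slice, the zeroth factor is $e$. Hence the only surviving words are those in which the factors $\nabla e$ occur in adjacent pairs. Using $d\theta_0=-\sum ds_i\,ds_{i+1}$, we obtain
$$\operatorname{tr}\prod_{i=0}^N(e+ds_i\nabla e)=\sum_\ell\frac{(d\theta_0)^\ell}{\ell!}\operatorname{tr}\big(e(\nabla e)^{2\ell}\big).$$
Only $\ell=(k+p)/2$ contributes. Moreover $n+\ell=N/2$ and $(d\theta_0)^{N/2}=\pm(N/2)!\,ds_1\cdots ds_N$. Therefore
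$$\operatorname{Av}_\lambda\Phi_N(E_\lambda)=\pm\frac{k!}{r\,\ell!}\,\frac{(N/2)!}{N!}\int_W\Xi\operatorname{tr}\big(e(\nabla e)^{2\ell}\big).$$

*Step 3: integrating over $W$.* Outside the product of $M$ with the unit ball, $e$ depends on at most $\dim M+1<p$ variables, so the integrand vanishes. Inside, $e$ is a block sum, and the block $(1-P_0)\otimes\mathfrak b'$ contributes nothing for the same reason.

The curvature of the other block $P_0\otimes\mathfrak b$ is the sum of the curvatures of its factors. The projection $P_0$ has rank one, and its curvature is
$$\operatorname{tr}P_0(\nabla P_0)^2=\sum_u(d\eta_u-\eta_u\zeta_u)(d\eta_u+\eta_u\zeta_u)=\sum_ud(\eta_u^2)\,\zeta_u.$$
Applying $\Xi$ to its $k$-th power gives, up to sign,
$$\xi_M=\sum\xi(1,y_{v_1},\dots,y_{v_k})\,d(\eta_{v_1}^2)\cdots d(\eta_{v_k}^2).$$
The form $k!\,\xi_M$ is the usual Čech–de Rham representative of the pullback of $\xi$ to $M$.

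The integral over $W$ thus vanishes for degree reasons unless $\dim M=k$. In that case it equals
$$\pm\binom\ell k\int_M\xi_M\int_{\mathbb R^{2j}}\operatorname{tr}\big(\mathfrak b\,(d\mathfrak b)^{2j}\big).$$
The last integral is nonzero because $\mathfrak b$ is a Bott projection. ∎

**Proposition 5.2.** *Let $A$ be admissible, let $(M_i,c_i)$ be finitely many test cycles in $S^p$, and let $z_i\in\mathbb C$. If*
$$\sum_iz_i\operatorname{Av}_\lambda[M_i,\lambda]=0\quad\text{in }K_p^{\rm top}(A)\otimes\mathbb C,$$
*then $\sum_iz_i[M_i]=0$ in $\bigoplus_c\bigoplus_kH_k(Z_c;\mathbb C)$.*

*Proof.* Since $\mathbb C$ is flat over $\mathbb Z$, the given relation is a complex combination of finitely many integral relations among the $[M_i,\lambda]$. After stabilization, each integral relation is realized by a path of idempotents over $C(W,A)$. Its endpoints are direct sums of the $E_{i,\lambda}$ and constant scalar idempotents.

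Fix $g$, $k\equiv p\pmod 2$, and a class $\xi\in H^k(Z_g;\mathbb C)$. Choose $a,\varepsilon$ by Proposition 4.2. Then choose $L\ge L_0$ large enough for Lemma 5.1. Proposition 4.2 gives
$$\frac{N!}{(N/2)!}\sum_iz_i\operatorname{Av}_\lambda\Phi_N(E_{i,\lambda})\longrightarrow0.$$
By Lemma 5.1, the absolute value of this expression is independent of $N$ and equals
$$|c_{k,p,r}|\cdot\Big|\sum_{c_i=g,\ \dim M_i=k}z_i\langle\xi,[M_i]\rangle\Big|.$$
So it is zero. As $g$, $k$ and $\xi$ were arbitrary, the proposition follows. ∎

## 6. Proofs of the theorems

We use Lück's equivariant Chern character [Lü] in the following form. Let $\mathcal H^?_*$ be a proper equivariant homology theory whose coefficients at finite groups $H$ form the Mackey functor $K_0(\mathbb CH)$ in even degrees and vanish in odd degrees. Induction along the multiplication map $Z_G(H)\times H\to G$ gives pairings
$$\pi_k^s(BZ_G(H)_+)\otimes\mathcal H_i^H(\mathrm{pt})\longrightarrow\mathcal H^G_{k+i}(\underline EG).$$
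Lück's theorem implies that their images span the target rationally.

The space $K_0(\mathbb CH)\otimes\mathbb C$ is spanned by the classes induced from $\operatorname{Av}_\lambda[q_\lambda]$, as $c$ ranges over $H$. Also, stable homotopy is framed bordism and agrees rationally with homology. We therefore have a surjection
$$\bigoplus_c\ \bigoplus_{k\equiv n\ (2)}H_k(Z_c;\mathbb C)\longrightarrow\mathcal H_n^G(\underline EG)\otimes\mathbb C,\qquad[M]\longmapsto\operatorname{Av}_\lambda\big([M]\otimes[q_\lambda]\big).\tag{6}$$
Every element of its source is a combination of test cycles in one sphere $S^p$, with $p\equiv n\pmod2$ large.

Suppose a homomorphism from $\mathcal H_n^G(\underline EG)$ to the K-theory of an admissible algebra sends $[M]\otimes[q_\lambda]$ to $[M,\lambda]$, up to Bott periodicity and a sign depending on degrees. By Proposition 5.2, its composite with (6) is injective. Since (6) is surjective, the homomorphism is rationally injective. It remains to recall why the assembly maps have this standard description.

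*Proof of Theorems A and C.* Let $\widetilde M\to M$ be the $Z_c$-cover, with $\langle c\rangle$ acting trivially, and put $Y=G\times_{Z_c\times\langle c\rangle}\widetilde M$. This is a proper $G$-space with quotient $M$.

The one-dimensional representation of $\langle c\rangle$ corresponding to $q_\lambda$ induces a $G$-line bundle on $Y$. Its fibrewise $\ell^2$-sections over $M$, with the zero operator, define a class $y\in KK^G(C_0(Y),C(M))$. The class $[M]\otimes[q_\lambda]$ is the product of $y$ with the fundamental class of the framed manifold $M$. That fundamental class is given by the Bott element followed by the inclusion $C_0(M\times\mathbb R^{2j})\subset C_0(\mathbb R^p)$.

Since the operator in $y$ is zero, assembly with coefficients in $C(M)$ sends $y$ to the flat bundle with fibre $q_\lambda A$, namely $[Pq_\lambda]\in K_0(C(M,A))$. Assembly is natural for homomorphisms of coefficient algebras, and the Bott element is a difference of two homomorphisms from $C(M)$ to matrices over $C(M\times S^{2j})$. Hence assembly sends $[M]\otimes[q_\lambda]$ to $\pm[M,\lambda]$.

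This applies both to $A=\mathcal A$ and to $A=C_r^*G$, and proves the two theorems. ∎

*Proof of Theorem B.* The source and target commute with the directed union of the countable subgroups of $G$. So we may assume that $G$ is countable. We use two known facts about $I=\mathcal S,\mathcal K$.

- The ring $I$ satisfies excision, and $K_*(I)\to K_*^{\rm top}(\mathcal K)$ is an isomorphism [SW, CT].
- The map $K_*(IH)\to KH_*(IH)$ is an isomorphism for every group $H$. This is [CT, Theorem 8.2.5 and Remark 8.2.6], applied as in [CTa, §4]. It uses only that $I=I^2$ and that $I$ is stable under tensoring with trace class operators.

For $KH$, the families of finite and virtually cyclic subgroups give the same source of assembly [BL]. So we may replace $E_{\mathcal{VCY}}G$ by $\underline EG$. For finite $H$ we have $K_*(IH)=K_0(\mathbb CH)\otimes K_*^{\rm top}(\mathbb C)$, so (6) applies.

On the classes in (6), algebraic assembly is the Loday pairing
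$$(BZ_c)_+\wedge\mathbf K(I\langle c\rangle)\to\mathbf K(IG).$$
It comes from the action of $Z_c$ by natural automorphisms of the induction functor from $\langle c\rangle$ to $G$. By naturality, comparison with topological K-theory carries it to the same pairing with values in $\mathbf K^{\rm top}(\mathcal A_{\max}G)$.

Over $M\to BZ_c$, that pairing sends $q_\lambda$ to the flat bundle $[Pq_\lambda]$. Evaluating on the framed bordism class of $M$ gives $\pm[M,\lambda]$, up to Bott periodicity. The composite in Theorem B is therefore rationally injective. ∎
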